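\documentclass[reqno]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}

\title[A Nash--Kuiper theorem with a dimension-free exponent]{A Nash--Kuiper theorem in $\R^{2n}$ with a dimension-free H\"older exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every short immersion of a compact $n$-dimensional Riemannian manifold into $\R^{2n}$ is a uniform limit of $C^{1,\theta}$ isometric immersions, provided that $\theta<3/5$ and the metric is of class $C^{2\theta}$. The same holds for embeddings. For $n\geq3$ the exponents known before were below $1/n$. The relation between the regularity of the metric and that of the immersion is sharp. In particular, for $C^{1}$ metrics we reach $C^{1,1/2}$ in every dimension, and the exponent $1/2$ is optimal.
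\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\M$ be a smooth compact manifold of dimension $n\geq2$, with or without boundary, and let $g$ be a Riemannian metric on $\M$. A $C^{1}$ map $u:\M\to\R^{d}$ is an isometric immersion if the pullback $u^{\sharp}e$ of the Euclidean metric equals $g$. In a chart this is the system
\begin{align*}
\partial_{i}u\cdot\partial_{j}u=g_{ij}
\end{align*}
of $n_{\ast}=n(n+1)/2$ equations. An immersion with $u^{\sharp}e\leq g$ is called short. We write $C^{\beta}$ for $C^{0,\beta}$ if $0<\beta\leq1$, and for $C^{1,\beta-1}$ if $1<\beta<2$.

Nash \cite{N} and Kuiper \cite{Ku} proved that for $d\geq n+1$ every short immersion is a uniform limit of $C^{1}$ isometric immersions. The question of how far this extends to $C^{1,\theta}$ goes back to Borisov \cite{B}. In codimension one, Conti, De Lellis and Sz\'ekelyhidi \cite{CDS} obtained $\theta<1/(1+2n_{\ast})$ locally. Improvements in \cite{DIS,CHI} led to the present local range $\theta<1/(2n-1)$, due to Inauen \cite{I}. A method for passing to compact manifolds was developed by Cao and Sz\'ekelyhidi \cite{CS1}.

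More is known when the codimension is large. K\"all\'en \cite{Ka} then reached every $\theta<\beta/2$ for $C^{\beta}$ metrics; see also \cite{DI,CI}. For $C^{2}$ metrics on a ball, every $\theta<1$ is attained in codimension $n_{\ast}-n+1$. This is due to Lewicka \cite{L} for $n=2$, and to Cao, Hirsch, Inauen and Lewicka \cite{CHIL} in general. In an arbitrary codimension $k$, Lewicka and Li \cite{LL} obtained $\theta<1/(1+2n_{\ast}/k)$. In all these results, an exponent that stays away from zero as $n\to\infty$ requires a codimension of order $n^{2}$.

This paper concerns the target $\R^{2n}$ of Whitney's embedding theorem \cite{W}. Here Cao and Sz\'ekelyhidi \cite{CS2} obtained $\theta<1/(n+2)$ on compact manifolds for $n\geq3$. For $C^{1}$ metrics on simply connected domains, Zhao \cite{Z} raised this to $\theta<1/n$ for odd $n$ and to $\theta<1/(n+1)$ for even $n$. To our knowledge these are the best exponents so far for $n\geq3$; see the tables in \cite{IL2}. Our main result removes the dependence on the dimension.

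\begin{theorem}\label{main}
Let $n\geq2$, $d\geq2n$ and $0<\theta<3/5$, and let $g$ be of class $C^{2\theta}$. For every short immersion $\bar u\in C^{1}(\M,\R^{d})$ and every $\varepsilon>0$ there is an isometric immersion $u\in C^{1,\theta}(\M,\R^{d})$ with
\begin{align*}
\|u-\bar u\|_{C^{0}(\M)}<\varepsilon.
\end{align*}
If $\bar u$ is an embedding, $u$ can be chosen to be an embedding. If $\bar u$ is isometric, $u$ can be chosen with $\|u-\bar u\|_{C^{1}(\M)}<\varepsilon$.
\end{theorem}

The theorem includes the endpoint $\theta=\beta/2$ for $C^{\beta}$ metrics, $\beta<6/5$. One cannot go further in any codimension. This restriction is due to K\"all\'en \cite{Ka}, and we include a short proof of the following form of it.

\begin{theorem}\label{sharp}
Let $n\geq2$ and $0<\beta<2$. There is a $C^{\beta}$ metric on a ball in $\R^{n}$, of class $C^{1}$ if $\beta=1$, such that no neighborhood of the center has a $C^{1,\theta}$ isometric immersion into any $\R^{d}$ with $\theta>\beta/2$.
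\end{theorem}

Together, the two theorems determine the optimal exponent under the hypotheses of \cite{Z}.

\begin{corollary}
If $g$ is of class $C^{1}$, every short immersion of $(\M,g)$ into $\R^{2n}$ is a uniform limit of $C^{1,1/2}$ isometric immersions. For every $n\geq2$, this statement becomes false if $1/2$ is replaced by a larger number.
\end{corollary}

Shrinking a Whitney embedding until it is short gives a second consequence.

\begin{corollary}
Every compact $n$-manifold with a $C^{2}$ metric has a $C^{1,\theta}$ isometric embedding into $\R^{2n}$ for each $\theta<3/5$.
\end{corollary}

\begin{remark}
For $C^{2}$ metrics one would like to reach every $\theta<1$ in $\R^{2n}$, as \cite{L} does locally for $n=2$. We do not prove this. For $n\geq3$ the range $3/5\leq\theta<1$ remains open, and we have no reason to think that $3/5$ is a true threshold.
\end{remark}

The proof rests on two new ideas. First, the $i$-th normal component of the perturbation oscillates only in directions that make a small angle $\tau$ with the $i$-th coordinate axis. This corrects the diagonal of the metric error, and also its off-diagonal part if that part has relative size $\tau$. All $n_{\ast}$ entries are thus treated at a single frequency $\lambda$ with only $n$ normal vectors. The slow variation of the amplitudes would leave an off-diagonal error of order $\tau/\lambda$, which limits the scheme to $\theta<1/2$. The second idea removes this error. We couple corrugations in two normal directions, shifting the phase of each by the tangential displacement of the other, with opposite signs.

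Several other ingredients come from earlier work. Mollification with a quadratic commutator estimate is from \cite{CDS}, and the integration by parts against symmetric gradients is from \cite{CHI}. Inauen and Lewicka \cite{IL1} used, for $n=2$, stages with many steps in which each normal component keeps its own direction. The structure of earlier Hessians is also exploited in \cite{I}. Our use of disjoint supports is analogous to the Mikado flows of \cite{DS}. The passage from a von K\'arm\'an system to isometric immersions follows \cite{IL2}, and the localization is in the spirit of \cite{CS1}. We prove the versions that we need.

Section \ref{sec2} contains notation and three elementary lemmas. Theorem \ref{main} is proved in Section \ref{sec3}, by reduction to the local Proposition \ref{chart}. Section \ref{sec4} proves Theorem \ref{sharp} and explains where the number $3/5$ comes from.

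\section{Preliminaries}\label{sec2}

\subsection{Notation and mollification}
Let $\Sym_{n}$ be the space of symmetric $n\times n$ matrices, and let $\sym A=\frac12(A+A^{t})$. For $p,q\in\R^{n}$ put $p\odot q=\sym(p\otimes q)$ and $p^{\otimes2}=p\otimes p$. We will often use
\begin{align*}
\sym\nabla(fw)=\nabla f\odot w+f\sym\nabla w.
\end{align*}
For a function $f$ on an open subset of $\R^{n}$, set
\begin{align*}
\|f\|_{0}=\sup|f|,\qquad\|f\|_{r,\lambda}=\max_{0\leq j\leq r}\lambda^{-j}\|\nabla^{j}f\|_{0},\qquad\|f\|_{r}=\|f\|_{r,1}.
\end{align*}
The norm $\|f\|_{r,\lambda}$ is nonincreasing in $\lambda$, and $\|f_{1}f_{2}\|_{r,\lambda}\leq C(n,r)\|f_{1}\|_{r,\lambda}\|f_{2}\|_{r,\lambda}$. Let $\varphi_{\ell}$ be a standard radial mollifier supported in $B_{\ell}(0)$.

\begin{lemma}\label{moll}
If $f\in C^{\beta}$ with $0<\beta<2$, then $|f-f\ast\varphi_{\ell}|\leq C\|f\|_{C^{\beta}}\ell^{\beta}$.

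If $u\in C^{1}$ satisfies $|\nabla u-\nabla u(x)|\leq\kappa$ on $B_{\ell}(x)$, and $v=u\ast\varphi_{\ell}$, then at the point $x$, for all $j\geq0$,
\begin{gather*}
|v-u|\leq\kappa\ell,\qquad|\nabla v-\nabla u|\leq\kappa,\qquad|\nabla^{j+2}v|\leq C_{j}\kappa\ell^{-j-1},\\
\big|\nabla^{j}\big((u^{\sharp}e)\ast\varphi_{\ell}-v^{\sharp}e\big)\big|\leq C_{j}\kappa^{2}\ell^{-j}.
\end{gather*}
\end{lemma}

\begin{proof}
The first claim follows from Taylor's formula, since $\varphi_{\ell}$ is even. In the second, none of the left-hand sides changes when an affine map is subtracted from $u$. So we may assume that $u(x)=0$ and $|\nabla u|\leq\kappa$ on $B_{\ell}(x)$. The bounds then follow by differentiating the kernel.
\end{proof}

\subsection{Corrugations and integration by parts}
Fix a smooth function $\Gamma$ of period $30n$, supported in $[0,1]+30n\mathbb{Z}$, such that $\Gamma$ has mean $0$ and $(\Gamma')^{2}$ has mean $1$. Let $P$ be the primitive of $(\Gamma')^{2}-1$ with mean zero, and let $R$ be a periodic primitive of $\Gamma\Gamma'-P$. We call $\lambda^{-1}\alpha\Gamma(\lambda\psi)$ a corrugation with amplitude $\alpha$ and phase $\psi$.

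\begin{lemma}\label{corr}
Let $\alpha,\psi$ be smooth functions and $f=\lambda^{-1}\alpha\Gamma(\lambda\psi)$. With $\Gamma,P,R$ evaluated at $\lambda\psi$,
\begin{align*}
(\nabla f)^{\otimes2}={}&\alpha^{2}(\nabla\psi)^{\otimes2}-\lambda^{-1}\alpha^{2}P\,\nabla^{2}\psi+\lambda^{-2}\big(\Gamma^{2}(\nabla\alpha)^{\otimes2}-R\,\nabla^{2}(\alpha^{2})\big)\\
&+\sym\nabla\big(\lambda^{-1}\alpha^{2}P\,\nabla\psi+\lambda^{-2}R\,\nabla(\alpha^{2})\big).
\end{align*}
\end{lemma}

\begin{proof}
Both sides are equal to
\[
\alpha^{2}(\Gamma')^{2}(\nabla\psi)^{\otimes2}+\lambda^{-1}\Gamma\Gamma'\,\nabla\psi\odot\nabla(\alpha^{2})+\lambda^{-2}\Gamma^{2}(\nabla\alpha)^{\otimes2}.\qedhere
\]
\end{proof}

The integration by parts of \cite{CHI} is needed only in the following form, which is the chain rule.

\begin{lemma}\label{ibp}
Let $Z(x,t)\in\R^{n}$ be smooth, and $30n$-periodic with mean zero in $t$. Let $IZ$ be its primitive in $t$ with mean zero. Then
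\begin{align*}
e_{i}\odot Z(x,\lambda x_{i})=\sym\nabla\big[\lambda^{-1}IZ(x,\lambda x_{i})\big]-\lambda^{-1}(\sym\nabla_{x}IZ)(x,\lambda x_{i}).
\end{align*}
\end{lemma}

\section{The proof of Theorem \ref{main}}\label{sec3}

The theorem will follow from finitely many applications of the next proposition, one in each chart of an atlas.

\begin{prop}\label{chart}
Let $d\geq2n$ and $0<\theta<3/5$. There are $\eta,C_{\ast}>0$, depending only on $n,d,\theta$, with the following property. Let $U\subset\R^{n}$ be an open ball, and let $u\in C^{1,\theta}(\overline U,\R^{d})$, $h\in C^{2\theta}(\overline U,\Sym_{n})$ and $\varrho\in C_{c}^{\infty}(U)$. Assume that $u^{\sharp}e\in C^{2\theta}(\overline U)$ and that
\begin{align*}
\|\nabla u-\iota\|_{0}\leq\eta,\qquad\|h-\Id\|_{0}\leq\eta,\qquad\varrho^{4}\leq\delta_{0}\leq\eta
\end{align*}
for a linear isometry $\iota:\R^{n}\to\R^{d}$ and a number $\delta_{0}>0$. Then there is $\tilde u\in C^{1,\theta}(\overline U,\R^{d})$, equal to $u$ outside $\supp\varrho$, such that
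\begin{align*}
\tilde u^{\sharp}e=u^{\sharp}e+\varrho^{4}h,\qquad\|\tilde u-u\|_{1}\leq C_{\ast}\delta_{0}^{1/2}.
\end{align*}
\end{prop}

To leading order, a normal perturbation $\phi$ and a tangential perturbation $w/2$ change the induced metric by
\begin{align*}
\mathcal{L}_{B}(\phi,w):=\nabla\phi^{t}\nabla\phi-2\sum_{i=1}^{n}\phi_{i}B^{i}+\sym\nabla w,\qquad\phi,w:\cO\to\R^{n}.
\end{align*}
Here $\cO\subset\R^{n}$ is open, and $B=(B^{1},\dots,B^{n})$ is a family of $\Sym_{n}$-valued fields that plays the role of the second fundamental form. We study $\mathcal{L}_{B}$ first. All constructions in the next two subsections are local formulas, so no constant depends on $\cO$.

\subsection{Construction of the perturbations}
For a large number $\Lambda$, put
\begin{align*}
\lambda=\Lambda^{5},\qquad\tau=\Lambda/\lambda=\Lambda^{-4}.
\end{align*}
In this subsection and the next, the letters $i,l,m$ denote different indices in $\{1,\dots,n\}$. We say that $B$ is \emph{$K$-aligned} in a norm $\|\cdot\|$ if, for all such indices,
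\begin{align*}
\|B^{i}_{ii}\|\leq K,\qquad\|B^{i}_{il}\|,\ \|B^{i}_{ll}\|\leq K\Lambda^{-4},\qquad\|B^{i}_{lm}\|\leq K\Lambda^{-9}.
\end{align*}

\begin{lemma}\label{step}
Let $r\geq1$, $C_{0}\geq1$ and $\Lambda\geq\Lambda_{0}(n)$. Let $E\in C^{\infty}(\cO,\Sym_{n})$ satisfy
\begin{align*}
\|E_{ii}\|_{r+2}\leq1,\qquad\|E_{il}\|_{r+2}\leq\tau,
\end{align*}
and let $B$ be smooth and $C_{0}\Lambda^{3}$-aligned in $\|\cdot\|_{r+2}$. Then there are smooth $\phi,w$ such that $\mathcal{R}=\mathcal{L}_{B}(\phi,w)-10n\,\Id-E$ satisfies
\begin{align}\label{negl}
\|\mathcal{R}_{ii}\|_{r,\lambda}\leq C\Lambda^{-6},\qquad\|\mathcal{R}_{il}\|_{r,\lambda}\leq C\Lambda^{-10}.
\end{align}
Moreover $\|\phi\|_{r+2,\lambda}+\|w\|_{r+1,\lambda}\leq C\lambda^{-1}$, and $(\nabla^{2}\phi_{1},\dots,\nabla^{2}\phi_{n})$ is $C\Lambda^{5}$-aligned in $\|\cdot\|_{r,\lambda}$. The constant $C$ depends only on $n,r,C_{0}$.
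\end{lemma}

\begin{proof}
In this proof, $f=O(c)$ means $\|f\|_{r,\lambda}\leq Cc$. A symmetric field is \emph{negligible} if it obeys the bounds \eqref{negl}. Thus $O(\tau^{2})$ is allowed on the diagonal, while $O(\lambda^{-2})$, $O(\tau^{3})$ and $O(\tau^{2}/\lambda)$ are allowed in every entry. We write $F\equiv F'$ if $F-F'$ is the sum of a negligible field and a field $\sym\nabla w$ with $\|w\|_{r+1,\lambda}\leq C\lambda^{-1}$. We have to find $\phi$ with
\begin{align}\label{goal}
\nabla\phi^{t}\nabla\phi-2\sum_{i}\phi_{i}B^{i}\equiv10n\,\Id+E.
\end{align}

{\bf Step 1. Definition of $\phi$.}
Each component $\phi_{i}$ will be a sum of $5n-4$ corrugations whose phases satisfy $|\lambda\psi-\lambda x_{i}|\leq2$. For each of them we use a different translate $\Gamma(\cdot-6k)$, $0\leq k<5n$, of the profile. Their supports are then disjoint. Hence $\nabla\phi^{t}\nabla\phi$ is the sum of $(\nabla f)^{\otimes2}$ over all the corrugations $f$ in all the components.

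Define
\begin{align}\label{amp}
a_{il}=1+\operatorname{sign}(l-i)\frac{E_{il}}{4\tau},\qquad a_{ii}=10n+E_{ii}-8(n-1)-\sum_{l\neq i}a_{li}.
\end{align}
Then $3/4\leq a_{il}\leq5/4$ and $a_{ii}\geq1$. We put the corrugation $\lambda^{-1}\sqrt{a_{ii}}\,\Gamma(\lambda x_{i})$, with its own translate of $\Gamma$, into $\phi_{i}$. By Lemma \ref{corr}, its contribution is $\equiv a_{ii}e_{i}^{\otimes2}$.

Next fix an ordered pair $(i,l)$, and write $a=a_{il}$ and $\varsigma=\operatorname{sign}(l-i)$. This pair receives four translates $\Gamma_{1},\dots,\Gamma_{4}$ in the component $i$ and one translate $\Gamma_{0}$ in the component $l$. Let $P_{0},\dots,P_{4}$ be the corresponding translates of $P$. Below, $j$ runs over $1,\dots,4$. Set
\begin{gather*}
\vartheta_{j}=\Lambda x_{l}+\tfrac{j\pi}{2},\qquad h_{j}=2+\cos\vartheta_{j},\qquad\omega_{j}=\varsigma\tau\cos\vartheta_{j},\qquad z_{j}=\varsigma\lambda^{-1}a\sin\vartheta_{j},\\
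p_{0}=\lambda^{-1}aP_{0}(\lambda x_{l}),\qquad p_{j}=\lambda^{-1}h_{j}P_{j}(\lambda x_{i}+\lambda z_{j}),\\
q_{j}=\omega_{j}p_{0},\qquad q_{0}=\sum_{j}\omega_{j}p_{j}.
\end{gather*}
Define the phases and the corrugations
\begin{align*}
\psi_{j}&=x_{i}+z_{j}+q_{j},&f_{j}&=\lambda^{-1}\sqrt{h_{j}}\,\Gamma_{j}(\lambda\psi_{j}),\\
\psi_{0}&=x_{l}-q_{0},&f_{0}&=\lambda^{-1}\sqrt{a}\,\Gamma_{0}(\lambda\psi_{0}).
\end{align*}
We put $f_{1},\dots,f_{4}$ into $\phi_{i}$ and $f_{0}$ into $\phi_{l}$. The condition on the phases holds for large $\Lambda$, since $|\lambda z_{j}|\leq5/4$ and $|\lambda q_{j}|+|\lambda q_{0}|\leq C(n)\tau$. Doing this for all ordered pairs defines $\phi$.

{\bf Step 2. Size of the derivatives.}
For the fixed pair $(i,l)$, write $f\in S(c;\mu,\mu')$ if
\[
|\partial^{\gamma}f|\leq Cc\,\mu^{\gamma_{i}}(\mu')^{\gamma_{l}}\qquad\text{for all multi-indices with }|\gamma|\leq r+2.
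\]
So a derivative in $x_{i}$ costs $\mu$, a derivative in $x_{l}$ costs $\mu'$, and the other derivatives cost nothing. By the product and chain rules,
\begin{equation}\label{sizes}
\begin{gathered}
z_{j}\in S(\lambda^{-1};1,\Lambda),\qquad p_{0}\in S(\lambda^{-1};1,\lambda),\qquad p_{j}\in S(\lambda^{-1};\lambda,\Lambda),\\
q_{j}\in S(\tau/\lambda;1,\lambda),\qquad q_{0}\in S(\tau/\lambda;\lambda,\Lambda).
\end{gathered}
\end{equation}
Let $f_{j}^{\circ}$ and $f_{0}^{\circ}$ be obtained from $f_{j}$ and $f_{0}$ by dropping $q_{j}$ and $q_{0}$ from the phases. Put also $\tilde p_{j}=\lambda^{-1}h_{j}P_{j}(\lambda\psi_{j})$ and $\tilde p_{0}=\lambda^{-1}aP_{0}(\lambda\psi_{0})$. The formula $G(s+t)-G(s)=t\int_{0}^{1}G'(s+\xi t)\,d\xi$ gives
\begin{equation}\label{split}
\begin{gathered}
f_{j}^{\circ}\in S(\lambda^{-1};\lambda,\Lambda),\qquad f_{0}^{\circ}\in S(\lambda^{-1};1,\lambda),\\
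f_{k}-f_{k}^{\circ},\ \ \tilde p_{k}-p_{k}\in S(\tau/\lambda;\lambda,\lambda)\qquad(0\leq k\leq4).
\end{gathered}
\end{equation}
Since $\tau\lambda=\Lambda$, we read off from \eqref{split} that
\[
\partial_{i}^{2}f_{j}=O(\Lambda^{5}),\qquad\partial_{i}\partial_{k}f_{j},\ \partial_{k}^{2}f_{j}=O(\Lambda),\qquad\partial_{k}\partial_{k'}f_{j}=O(\Lambda^{-4})
\]
whenever $i,k,k'$ are distinct. The same holds for $f_{0}$ with $l$ in place of $i$, and for the corrugation with amplitude $\sqrt{a_{ii}}$. This proves the claims about $\phi$ and its Hessians.

{\bf Step 3. The contribution of a pair.}
We claim that
\begin{align}\label{pair}
\sum_{k=0}^{4}(\nabla f_{k})^{\otimes2}\equiv8e_{i}^{\otimes2}+a\,e_{l}^{\otimes2}+4\varsigma\tau a\,e_{i}\odot e_{l}.
\end{align}
Apply Lemma \ref{corr} to each $f_{k}$. The term with the factor $\lambda^{-2}$ in its first line is negligible. Indeed, for $f_{0}$ it is $O(\lambda^{-2})$, and for $f_{j}$ it is $O(\tau^{2})e_{l}^{\otimes2}$, because $h_{j}$ depends only on $\Lambda x_{l}$. By \eqref{sizes}, each $\nabla^{2}\psi_{k}$ is $O(\tau\lambda)$ on the diagonal and $O(\tau\Lambda)$ off it. So $(\tilde p_{k}-p_{k})\nabla^{2}\psi_{k}$ is negligible, by \eqref{split}. Therefore
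\[
\sum_{k=0}^{4}(\nabla f_{k})^{\otimes2}\equiv T_{1}+T_{2}+T_{3},
\]
where
\begin{gather*}
T_{1}=\sum_{j}h_{j}(\nabla\psi_{j})^{\otimes2},\qquad T_{2}=a(\nabla\psi_{0})^{\otimes2}-\sum_{j}p_{j}\nabla^{2}z_{j},\\
T_{3}=\sum_{j}\big(p_{0}\nabla^{2}(\omega_{j}p_{j})-p_{j}\nabla^{2}q_{j}\big).
\end{gather*}
A prime on $\omega_{j}$ will denote $\partial_{l}$, so that $\omega_{j}'=O(\tau\Lambda)$ and $\omega_{j}''=O(\tau\Lambda^{2})$.

For $T_{1}$, we have $\nabla\psi_{j}=e_{i}+\varsigma(X\cos\vartheta_{j}+Y\sin\vartheta_{j})$ with
\[
X=\tau(ae_{l}+\nabla p_{0}),\qquad Y=\lambda^{-1}\nabla a-\tau\Lambda p_{0}e_{l}.
\]
Since $\sum_{j}e^{\sqrt{-1}k\vartheta_{j}}=0$ for $k=1,2,3$, we get exactly
\[
T_{1}=8e_{i}^{\otimes2}+4\varsigma\,e_{i}\odot X+4X^{\otimes2}+4Y^{\otimes2}.
\]
The $l$-th component of $X$ is $O(\tau)$, its other components are $O(\tau/\lambda)$, and $Y=O(\lambda^{-1})$. So the last two terms are negligible. Also $e_{i}\odot\nabla p_{0}=\sym\nabla(p_{0}e_{i})$. Hence
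\[
T_{1}\equiv8e_{i}^{\otimes2}+4\varsigma\tau a\,e_{i}\odot e_{l}.
\]

For $T_{2}$, the $i$-th component of $\nabla q_{0}$ is $O(\tau)$ and the others are $O(\tau^{2})$. So $a(\nabla q_{0})^{\otimes2}$ is negligible. Moreover
\[
\nabla^{2}z_{j}=2\omega_{j}\,e_{l}\odot\nabla a+a\omega_{j}'e_{l}^{\otimes2}+\varsigma\lambda^{-1}\sin\vartheta_{j}\,\nabla^{2}a.
\]
After multiplication by $p_{j}$, the last two terms are $O(\tau^{2})e_{l}^{\otimes2}$ and $O(\lambda^{-2})$. Thus
\begin{align*}
T_{2}&\equiv a\,e_{l}^{\otimes2}-2a\,e_{l}\odot\nabla q_{0}-2q_{0}\,e_{l}\odot\nabla a\\
&=a\,e_{l}^{\otimes2}-2\sym\nabla(aq_{0}e_{l})\equiv a\,e_{l}^{\otimes2}.
\end{align*}
This is the point where the error $2q_{0}\,e_{l}\odot\nabla a$, of order $\tau/\lambda$, is removed.

The $j$-th summand of $T_{3}$ equals
\[
(q_{j}\nabla^{2}p_{j}-p_{j}\nabla^{2}q_{j})+2\omega_{j}'p_{0}\,e_{l}\odot\nabla p_{j}+\omega_{j}''p_{0}p_{j}\,e_{l}^{\otimes2}.
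\]
The bracket is $\sym\nabla(q_{j}\nabla p_{j}-p_{j}\nabla q_{j})$, and the last term is $O(\tau^{3})$. For the middle term,
\[
\omega_{j}'p_{0}\,e_{l}\odot\nabla p_{j}=\sym\nabla(\omega_{j}'p_{0}p_{j}e_{l})-p_{j}\,e_{l}\odot\nabla(\omega_{j}'p_{0}).
\]
Since $\omega_{j}'p_{0}\in S(\tau^{2};1,\lambda)$, the final term here is $O(\tau^{2})$ in the entry $(l,l)$ and $O(\tau^{2}/\lambda)$ elsewhere. So $T_{3}\equiv0$. By \eqref{sizes}, every vector field whose symmetric gradient we discarded is bounded by $C\lambda^{-1}$ in $\|\cdot\|_{r+1,\lambda}$. This proves \eqref{pair}.

Now sum \eqref{pair} over all ordered pairs and add the terms $a_{ii}e_{i}^{\otimes2}$. By \eqref{amp}, the entry $(i,i)$ of the result is $10n+E_{ii}$, and the entry $(i,l)$ is $2\tau\operatorname{sign}(l-i)(a_{il}-a_{li})=E_{il}$. Hence $\nabla\phi^{t}\nabla\phi\equiv10n\,\Id+E$.

{\bf Step 4. The terms with $B$.}
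Let $f$ be any of the corrugations in a component $\phi_{i}$. By Step 2,
\[
f=\lambda^{-1}V(x,\lambda x_{i})+O(\Lambda^{-9}).
\]
Here $V(x,t)$ is $\sqrt{h_{j}}\,\Gamma_{j}(t+\lambda z_{j})$, or a translate of $\Gamma(t)$ times the square root of a coefficient from \eqref{amp}. In each case $V$ is bounded and has mean zero in $t$. Its $t$-derivatives cost nothing, and its $x$-derivatives cost at most $\Lambda$.

The field $B^{i}$ is $O(\Lambda^{3})$ on the diagonal and $O(\Lambda^{-1})$ off it, so $O(\Lambda^{-9})B^{i}$ is negligible. Write
\[
B^{i}=B^{i}_{ii}\,e_{i}^{\otimes2}+e_{i}\odot b+B',\qquad b=2\sum_{l\neq i}B^{i}_{il}e_{l},
\]
where the $i$-th row and column of $B'$ vanish. Then $\lambda^{-1}VB'$ is $O(\Lambda^{-6})$ on the diagonal and $O(\Lambda^{-11})$ off it, so it is negligible.

Lemma \ref{ibp} with $Z=\lambda^{-1}Vb$ leaves the remainder $O(\lambda^{-2}\cdot\Lambda\cdot\Lambda^{-1})=O(\Lambda^{-10})$. With $Z=\lambda^{-1}VB^{i}_{ii}e_{i}$ it leaves $e_{i}\odot Z'$, where $Z'=-\lambda^{-2}\nabla_{x}I(VB^{i}_{ii})$ again has mean zero in $t$. A second application leaves $O(\lambda^{-3}\cdot\Lambda^{2}\cdot\Lambda^{3})=O(\Lambda^{-10})$. The vector fields produced by the lemma are bounded by $C\lambda^{-2}\Lambda^{3}\leq C\lambda^{-1}$ in $\|\cdot\|_{r+1,\lambda}$. Thus $fB^{i}\equiv0$, and \eqref{goal} follows.
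\end{proof}

\subsection{Construction of a stage}
We now repeat Lemma \ref{step} a fixed large number of times.

\begin{prop}\label{stage}
Let $0<\theta<3/5$. There are $N\geq3$, $\sigma\geq24$ and $C$, depending only on $n$ and $\theta$, such that the following holds for all $\Lambda\geq\Lambda_{1}(n,\theta)$, with $\Delta=\Lambda^{\sigma}$. If $H,A^{1},\dots,A^{n}\in C^{\infty}(\cO,\Sym_{n})$ satisfy
\[
\|H-\Id\|_{N}\leq\Lambda^{-6},\qquad\|A^{i}\|_{N}\leq\Lambda^{-6},
\]
then there are smooth $\phi,w:\cO\to\R^{n}$ with
\begin{gather*}
\|\mathcal{L}_{A}(\phi,w)-H\|_{0}\leq\Lambda^{-8}\Delta^{-1},\qquad\|\phi\|_{1}+\|w\|_{1}\leq C,\\
\|\nabla^{2}\phi\|_{0}+\|\nabla^{2}w\|_{0}\leq C\Lambda^{-8}\Delta^{\frac{1}{2\theta}-\frac12}.
\end{gather*}
\end{prop}

\begin{proof}
Choose $s$ with $\max\{1,10\theta\}<s<6$, and then an integer $Q$ so large that
\[
\sigma:=sQ-8\geq\max\{24,\ 2\theta(5Q+7)\}.
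\]
Let $N=2Q+1$ and $c_{k}=c_{0}\Lambda^{-sk}$, where $c_{0}$ is fixed by $10n\sum_{k=0}^{Q-1}c_{k}=1$. For $\Lambda\geq2$ we have $1/(20n)\leq c_{0}\leq1$.

Starting from $\phi^{(0)}=w^{(0)}=0$, we construct $\phi^{(k)},w^{(k)}$ for $k\leq Q$. Put
\[
E^{(k)}=H-10n\sum_{j=k}^{Q-1}c_{j}\,\Id-\mathcal{L}_{A}(\phi^{(k)},w^{(k)}),\qquad B^{(k)}=\big(A^{i}+\nabla^{2}\phi^{(k)}_{i}\big)_{i=1}^{n}.
\]
The inductive claim is that, in the norm $\|\cdot\|=\|\cdot\|_{N-2k,\lambda^{k}}$,
\begin{align}\label{indk}
\|E^{(k)}_{ii}\|\leq c_{k},\qquad\|E^{(k)}_{il}\|\leq\tau c_{k},\qquad B^{(k)}\text{ is }Cc_{k}^{1/2}\lambda^{k}\Lambda^{3}\text{-aligned}.
\end{align}
The constant may grow with $k$, but does not depend on $\Lambda$. For $k=0$ and large $\Lambda$, this follows from the hypotheses.

Assume \eqref{indk} for some $k<Q$. Apply Lemma \ref{step}, in the variable $\lambda^{k}x$ and with $r=N-2k-2$, to $E^{(k)}/c_{k}$ and $B^{(k)}/(c_{k}^{1/2}\lambda^{k})$. Call the output $\hat\phi,\hat w,\mathcal{R}$, and set
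\begin{gather*}
\phi'(x)=c_{k}^{1/2}\lambda^{-k}\hat\phi(\lambda^{k}x),\qquad w'(x)=c_{k}\lambda^{-k}\hat w(\lambda^{k}x),\\
\phi^{(k+1)}=\phi^{(k)}+\phi',\qquad w^{(k+1)}=w^{(k)}+w'-2\sum_{i}\phi'_{i}\nabla\phi^{(k)}_{i}.
\end{gather*}
Then
\begin{align*}
\mathcal{L}_{A}(\phi^{(k+1)},w^{(k+1)})-\mathcal{L}_{A}(\phi^{(k)},w^{(k)})&=\mathcal{L}_{B^{(k)}}(\phi',w')\\
&=10nc_{k}\Id+E^{(k)}+c_{k}\mathcal{R}(\lambda^{k}x).
\end{align*}
So $E^{(k+1)}=-c_{k}\mathcal{R}(\lambda^{k}x)$. Since $s<6$, we have $C\Lambda^{-6}c_{k}\leq c_{k+1}$ for large $\Lambda$. Hence \eqref{negl} gives the bounds on $E^{(k+1)}$. The Hessians of $\phi'$ are $Cc_{k}^{1/2}\lambda^{k+1}$-aligned, and $c_{k}^{1/2}\leq c_{k+1}^{1/2}\Lambda^{3}$. Since also $c_{k}^{1/2}\lambda^{k}$ increases with $k$, the claim \eqref{indk} holds for $k+1$.

At the end, $\|E^{(Q)}\|_{0}\leq nc_{Q}\leq\Lambda^{-sQ}=\Lambda^{-8}\Delta^{-1}$, because $nc_{0}\leq1$. At each step $\|\phi'\|_{3,\lambda^{k+1}}\leq Cc_{k}^{1/2}\lambda^{-k-1}$. Consequently $\|\nabla\phi^{(k)}\|_{2,\lambda^{k}}\leq C$, and so
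\[
\|w^{(k+1)}-w^{(k)}\|_{2,\lambda^{k+1}}\leq Cc_{k}^{1/2}\lambda^{-k-1}.
\]
Summing over $k$, we find that $\phi=\phi^{(Q)}$ and $w=w^{(Q)}$ are bounded in $C^{1}$. Their second derivatives are at most
\[
Cc_{Q-1}^{1/2}\lambda^{Q}\leq C\Lambda^{5Q+3-sQ/2}=C\Lambda^{5Q-1}\Delta^{-1/2}\leq C\Lambda^{-8}\Delta^{\frac{1}{2\theta}-\frac12}.\qedhere
\]
\end{proof}

\subsection{Mollification and iteration}

\begin{proof}[Proof of Proposition \ref{chart}]
{\bf Step 1. Parameters and cutoffs.}
Let $N$ and $\Delta=\Lambda^{\sigma}$ be as in Proposition \ref{stage}, and put
\[
\delta_{q}=\delta_{0}\Delta^{-q},\qquad\ell_{q}=\ell_{0}\Delta^{-q/(2\theta)}.
\]
We first choose $\Lambda$ large and then $\eta\leq\Lambda^{-7}$ small, both depending only on $n,d,\theta$. Last we choose $\ell_{0}$ small, depending on all the data.

Constants $C$, and those in $O(\cdot)$, which now refers to the supremum norm, depend only on $n,d,\theta$ and not on $\Lambda$. Constants $C'$ may depend on everything except $q$ and $\ell_{0}$. We write $o(X)$ for a quantity whose ratio to $X$ tends to zero as $\ell_{0}\to0$, uniformly in $q$ and $x$. Since $\theta<3/5$,
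\begin{align}\label{ells}
\ell_{q}^{2\theta}=o(\delta_{q}),\qquad\ell_{q}=o(\delta_{q}^{5/6}),\qquad\ell_{q}^{1+\theta}=o(\delta_{q}^{4/3}).
\end{align}
Fix a ball $U'$ with $\supp\varrho\subset U'\Subset U$. We take $\ell_{0}$ smaller than the distances from $\partial U'$ to $\supp\varrho$ and to $\partial U$. Mollifications are considered on $U'$ only.

Let $t=\varrho^{4}$. Fix a smooth $\chi:\R\to[0,1]$ with $\chi=0$ on $(-\infty,3]$ and $\chi=1$ on $[4,\infty)$, and let $F(s)=(1-\chi(s)^{2})s+\chi(s)^{2}$. Define
\begin{gather*}
t_{q}=\delta_{q}F(t/\delta_{q}),\qquad g_{q}=u^{\sharp}e+(t-t_{q})h,\\
\chi_{q}=\chi(t/\delta_{q+1}),\qquad\zeta_{q}=\chi(2t/\delta_{q+1}).
\end{gather*}
Then $\min\{t,\delta_{q}\}\leq t_{q}\leq4\delta_{q}$, and $t_{q}=t$ where $t\leq3\delta_{q}$. In particular $g_{0}=u^{\sharp}e$, and $g_{q}\to u^{\sharp}e+th$ uniformly.

On $\cO_{q}=\{t>2\delta_{q+1}\}$ let $\rho_{q}=(t_{q}-\delta_{q+1})^{1/2}$. There $\zeta_{q}=1$ and $\delta_{q+1}\leq\rho_{q}^{2}\leq4\delta_{q}$. Moreover $\rho_{q}^{2}\geq\delta_{q}/2$ where $t\geq\delta_{q}$. Considering the cases $t\leq4\delta_{q+1}$ and $t\geq4\delta_{q+1}$ separately, we find
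\begin{align}\label{incr}
g_{q+1}=g_{q}+\chi_{q}^{2}\rho_{q}^{2}h\ \text{ on }\cO_{q},\qquad g_{q+1}=g_{q}=u^{\sharp}e\ \text{ outside }\cO_{q}.
\end{align}
The functions $t_{q}/\delta_{q}$, $\chi_{q}$, $\zeta_{q}$ and $\rho_{q}/\delta_{q}^{1/2}$ are fixed smooth functions of $\varrho\,\delta_{q}^{-1/4}$, with bounded derivatives. Hence $\|t_{q}\|_{2}\leq C'$ and, for $1\leq j\leq N$,
\begin{align}\label{slow}
|\nabla^{j}\chi_{q}|,\ |\nabla^{j}\zeta_{q}|,\ \rho_{q}^{-1}|\nabla^{j}\rho_{q}|\leq C'\delta_{q}^{-j/4}=o(\ell_{q}^{-j}).
\end{align}
In particular $\|g_{q}\|_{C^{2\theta}}\leq C'$. Lemma \ref{moll} and \eqref{ells} then give
\begin{align}\label{gm}
g_{q}\ast\varphi_{\ell_{q}}=g_{q}+o(\delta_{q}),\qquad h\ast\varphi_{\ell_{q}}=h+o(1).
\end{align}

We construct $u_{q}\in C^{1}(\overline U,\R^{d})$, starting with $u_{0}=u$, such that
\begin{enumerate}
\item[(a)] $u_{q}=u$ on $\{t<\frac32\delta_{q}\}$;
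\item[(b)] $\|u_{q}^{\sharp}e-g_{q}\|_{0}\leq\Lambda^{-7}\delta_{q}$;
\item[(c)] $|\nabla u_{q}(x)-\nabla u_{q}(y)|\leq\Lambda^{-7}\delta_{q}^{1/2}$ whenever $|x-y|\leq\ell_{q}$;
\item[(d)] $\|u_{q}-u_{q-1}\|_{1}\leq C\delta_{q-1}^{1/2}$ if $q\geq1$.
\end{enumerate}
For $q=0$ these hold once $\ell_{0}$ is small. Assume that they hold up to $q$. We drop the index $q$ from $\delta,\ell,\chi,\zeta,\rho$.

{\bf Step 2. Definition of $u_{q+1}$.}
Let $v=u_{q}\ast\varphi_{\ell}$ and $D=g_{q}\ast\varphi_{\ell}-v^{\sharp}e$. By (b), (c) and Lemma \ref{moll},
\begin{align}\label{data}
\|D\|_{N,1/\ell}\leq C\Lambda^{-7}\delta,\qquad\|\ell\nabla^{2}v\|_{N,1/\ell}\leq C\Lambda^{-7}\delta^{1/2}.
\end{align}
Better bounds hold on $\mathcal{F}=U'\cap\{t<\delta\}$. If $x\in\mathcal{F}$, then $t<\frac32\delta$ on $B_{\ell}(x)$, because $\ell=o(\delta^{1/4})$. On this ball $u_{q}=u$ and $g_{q}=u^{\sharp}e$. So Lemma \ref{moll} applies with $\kappa=C'\ell^{\theta}$. With norms taken on $\mathcal{F}$, we get
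\begin{equation}\label{fresh}
\begin{gathered}
\|D\|_{N,1/\ell}=o(\delta),\qquad\|\ell\nabla^{2}v\|_{N,1/\ell}=o(\delta^{1/2}),\\
\|\nabla v-\nabla u\|_{0}=o(\delta^{1/2}),\qquad\|v-u\|_{0}=o(\delta^{4/3}).
\end{gathered}
\end{equation}

By (d), $|\nabla v-\iota|\leq C\eta^{1/2}$. Fix $n$ orthonormal vectors normal to the range of $\iota$, which is possible since $d\geq2n$. Project them onto the normal space of $v$ and apply the Gram--Schmidt process. For small $\eta$ this gives orthonormal normal fields $\nu_{1},\dots,\nu_{n}$. These fields and $T=\nabla v(v^{\sharp}e)^{-1}$ are smooth functions of $\nabla v$. Hence they are bounded, and by \eqref{data} their derivatives of order $j$, $1\leq j\leq N$, are $O(\delta^{1/2}\ell^{-j})$.

On $\cO_{q}$ define
\[
H=h\ast\varphi_{\ell}+\rho^{-2}D,\qquad A^{i}=\ell\rho^{-1}\,\nu_{i}\cdot\nabla^{2}v.
\]
We use \eqref{data} where $t\geq\delta$, and \eqref{fresh} where $t<\delta$. Together with \eqref{slow}, this gives
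\[
\|H-\Id\|_{N,1/\ell}+\sum_{i}\|A^{i}\|_{N,1/\ell}\leq C\Lambda^{-7}+o(1)\leq\Lambda^{-6}.
\]
Apply Proposition \ref{stage} in the variable $x/\ell$, and multiply the resulting fields by $\ell$. We obtain $\phi,w$ on $\cO_{q}$ with
\begin{gather}
\nabla\phi^{t}\nabla\phi-2\rho^{-1}\sum_{i}\phi_{i}\,\nu_{i}\cdot\nabla^{2}v+\sym\nabla w=H+O(\Lambda^{-8}\Delta^{-1}),\label{model}\\
\|\phi\|_{1,1/\ell}+\|w\|_{1,1/\ell}\leq C\ell,\qquad|\nabla^{2}\phi|+|\nabla^{2}w|\leq C\Lambda^{-8}\Delta^{-1/2}\ell_{q+1}^{-1}.\label{pw}
\end{gather}
Set
\[
\Pi=\chi\rho\sum_{i}\phi_{i}\nu_{i}+\tfrac12\chi^{2}\rho^{2}\,Tw,\qquad u_{q+1}=u_{q}+\zeta(v-u_{q})+\Pi.
\]
The field $\Pi$ has compact support in $\cO_{q}$ and is extended by zero. Since $\zeta=0$ where $t\leq\frac32\delta_{q+1}$, property (a) holds for $q+1$.

{\bf Step 3. The metric error.}
On $\cO_{q}$ we have $u_{q+1}=v+\Pi$. Recall that $\nabla v^{t}\nu_{i}=0$, $\nabla v^{t}\nabla\nu_{i}=-\nu_{i}\cdot\nabla^{2}v$ and $\nabla v^{t}T=\Id$. Using \eqref{slow}, \eqref{pw} and the bounds on $\nu_{i}$ and $T$, we find
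\begin{align*}
2\sym(\nabla v^{t}\nabla\Pi)&=-2\chi\rho\sum_{i}\phi_{i}\,\nu_{i}\cdot\nabla^{2}v+\chi^{2}\rho^{2}\sym\nabla w+O(\delta^{3/2})+o(\delta),\\
\nabla\Pi&=\chi\rho\sum_{i}\nu_{i}\otimes\nabla\phi_{i}+O(\delta)+o(\delta^{1/2}).
\end{align*}
The set where $\chi\neq1$ lies in $\mathcal{F}$. There $\rho\phi_{i}\,\nu_{i}\cdot\nabla^{2}v$ and $D$ are $o(\delta)$, by \eqref{fresh}. So at the cost of $o(\delta)$ we may replace $\chi$ by $\chi^{2}$ in the term with $\nabla^{2}v$, and $\chi^{2}D$ by $D$. By \eqref{model}, \eqref{gm} and \eqref{incr},
\begin{align*}
u_{q+1}^{\sharp}e&=v^{\sharp}e+D+\chi^{2}\rho^{2}\,(h\ast\varphi_{\ell})+O(\Lambda^{-8}\delta_{q+1}+\delta^{3/2})+o(\delta)\\
&=g_{q+1}+O(\Lambda^{-8}\delta_{q+1}+\delta^{3/2})+o(\delta)\qquad\text{on }\cO_{q}.
\end{align*}

The set $U'\setminus\cO_{q}$ lies in $\mathcal{F}$, and near it $\Pi=0$ and $u_{q}=u$. There $|v-u||\nabla\zeta|=o(\delta)$ by \eqref{slow} and \eqref{fresh}, so
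\begin{align}\label{glue}
\nabla u_{q+1}=(1-\zeta)\nabla u+\zeta\nabla v+o(\delta).
\end{align}
Also $v^{\sharp}e=g_{q}\ast\varphi_{\ell}-D=u^{\sharp}e+o(\delta)$ there. Therefore
\[
u_{q+1}^{\sharp}e=(1-\zeta)u^{\sharp}e+\zeta v^{\sharp}e-\zeta(1-\zeta)(v-u)^{\sharp}e+o(\delta)=g_{q+1}+o(\delta).
\]
Outside $U'$ the error is zero. Since $\delta^{3/2}\leq\eta^{1/2}\Delta\,\delta_{q+1}$, our order of choosing $\Lambda,\eta,\ell_{0}$ gives (b) for $q+1$.

{\bf Step 4. The derivatives.}
By \eqref{glue} and \eqref{fresh}, on all of $U'$ we have
\[
\nabla u_{q+1}=\nabla v+\nabla\Pi+o(\delta^{1/2}).
\]
Together with Lemma \ref{moll} and \eqref{pw}, this gives (d) for $q+1$. Since $1/(2\theta)>5/6$ and $\sigma\geq24$, we have $\ell_{q+1}/\ell\leq\Lambda^{-8}\Delta^{-1/2}$. So \eqref{data}, \eqref{slow} and \eqref{pw} yield
\[
|\nabla^{2}v|+|\nabla^{2}\Pi|\leq C\delta^{1/2}\big(\ell^{-1}+\Lambda^{-8}\Delta^{-1/2}\ell_{q+1}^{-1}\big)\leq C\Lambda^{-8}\delta_{q+1}^{1/2}\ell_{q+1}^{-1}.
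\]
For $x,y\in U'$ with $|x-y|\leq\ell_{q+1}$, it follows that
\[
|\nabla u_{q+1}(x)-\nabla u_{q+1}(y)|\leq C\Lambda^{-8}\delta_{q+1}^{1/2}+o(\delta^{1/2})\leq\Lambda^{-7}\delta_{q+1}^{1/2}.
\]
If one of the two points is outside $U'$, both are outside $\supp\varrho$. There $u_{q+1}=u$, and the difference is $o(\delta_{q+1}^{1/2})$. This proves (c) for $q+1$.

{\bf Step 5. The limit.}
By (d), $u_{q}$ converges in $C^{1}$ to a map $\tilde u$ with $\|\tilde u-u_{q}\|_{1}\leq C\delta_{q}^{1/2}$. By (a) and (b), $\tilde u=u$ outside $\supp\varrho$ and $\tilde u^{\sharp}e=u^{\sharp}e+\varrho^{4}h$. If $\ell_{q+1}<|x-y|\leq\ell_{q}$, then (c) gives
\[
|\nabla\tilde u(x)-\nabla\tilde u(y)|\leq C\delta_{q}^{1/2}=C(\Delta\delta_{0})^{1/2}\ell_{0}^{-\theta}\ell_{q+1}^{\theta}\leq C(\Delta\delta_{0})^{1/2}\ell_{0}^{-\theta}|x-y|^{\theta}.
\]
Hence $\tilde u\in C^{1,\theta}(\overline U,\R^{d})$.
\end{proof}

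\subsection{Conclusion of the proof of Theorem \ref{main}}
We use the classical Nash--Kuiper theorem \cite{N,Ku} in the following form; for H\"older metrics see also \cite{CDS}. \emph{If $g$ is a H\"older continuous metric on $\M$ and $d\geq n+1$, then every short $C^{1}$ immersion (embedding) of $\M$ into $\R^{d}$ is a uniform limit of $C^{1}$ isometric immersions (embeddings).}

Embeddings of a compact manifold form an open set in $C^{1}$. It therefore suffices to approximate a given $C^{1}$ isometric immersion $u_{\ast}$, in the $C^{1}$ norm, by isometric immersions of class $C^{1,\theta}$. If $\partial\M\neq\emptyset$, we regard $\M$ as a domain in a larger manifold, and extend $g$ and $u_{\ast}$ to a neighborhood with the same regularity.

Let $\eta$ be given by Proposition \ref{chart}. Around each point of $\M$ choose coordinates in which $g=\Id$ at that point. Then $\nabla u_{\ast}$ is a linear isometry at that point. By compactness, $\M$ is covered by finitely many coordinate balls $U_{1},\dots,U_{J}$, each relatively compact in its chart, such that
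\[
|g-\Id|\leq\eta/2,\qquad|\nabla u_{\ast}-\iota_{j}|\leq\eta/2\qquad\text{on }U_{j},
\]
for some linear isometries $\iota_{j}$. Choose $\varrho_{j}\in C_{c}^{\infty}(U_{j})$ with $0\leq\varrho_{j}\leq1$ and $\sum_{j}\varrho_{j}^{4}=1$ on $\M$.

Let $\delta\in(0,\eta)$ be small, and let $u_{0}$ be a smooth map within $\delta^{2}$ of $(1-\delta)^{1/2}u_{\ast}$ in $C^{1}$. Below, $C$ may depend on $g$, $u_{\ast}$ and the cover, but not on $\delta$. The tensor
\[
h=\delta^{-1}(g-u_{0}^{\sharp}e)
\]
is of class $C^{2\theta}$ and satisfies $|h-g|\leq C\delta$ on $\M$. If $\partial\M\neq\emptyset$, we interpolate between $h$ and $g$ with a cutoff in a thin collar outside $\M$, so that this bound holds everywhere. For small $\delta$ we then have $|h-\Id|\leq\eta$ on every $U_{j}$.

For $j=1,\dots,J$ in turn, apply Proposition \ref{chart} in $U_{j}$ to $u_{j-1}$, $h$ and $\delta^{1/4}\varrho_{j}$, with $\delta_{0}=\delta$. Call the result $u_{j}$, and extend it by $u_{j-1}$ outside $U_{j}$. Inductively, $u_{j}\in C^{1,\theta}$ and
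\[
u_{j}^{\sharp}e=u_{0}^{\sharp}e+\delta\sum_{k\leq j}\varrho_{k}^{4}h\in C^{2\theta},\qquad\|u_{j}-u_{\ast}\|_{C^{1}}\leq C\delta^{1/2}.
\]
So, for small $\delta$, the hypotheses of the proposition hold at every step. The map $u=u_{J}$ satisfies $u^{\sharp}e=u_{0}^{\sharp}e+\delta h=g$ on $\M$, and $\|u-u_{\ast}\|_{C^{1}}\leq C\delta^{1/2}$. Since $\delta$ is arbitrarily small, the theorem follows. \qed

\section{Further analysis of the exponent}\label{sec4}

\begin{proof}[Proof of Theorem \ref{sharp}]
On the ball of radius $1/2$ let
\[
g=\Id+f(x_{2})\,e_{1}^{\otimes2},\qquad f(t)=\frac{|t|^{\beta}}{\log(1/|t|)},\qquad f(0)=0.
\]
This metric is of class $C^{\beta}$, and of class $C^{1}$ if $\beta=1$. Suppose that $u$ is a $C^{1,\theta}$ isometric immersion near the origin, with $\beta/2<\theta\leq1$. Restricting to the $(x_{1},x_{2})$-plane, we may assume $n=2$. Write $u(x)=u(0)+Lx+v(x)$ with $L=\nabla u(0)$. Then $|\nabla v|\leq C|x|^{\theta}$ and
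\[
g=L^{t}L+2\sym\nabla(L^{t}v)+\nabla v^{t}\nabla v.
\]
Choose $\chi_{1},\chi_{2}\in C_{c}^{\infty}(-1,1)$ with $\int\chi_{1}=1$ and $c:=\int|t|^{\beta}\chi_{2}''(t)\,dt\neq0$. This is possible because $|t|^{\beta}$ is not affine. Put $\Psi=\chi_{1}(x_{1}/\ell)\chi_{2}(x_{2}/\ell)$ and
\[
\mathcal{K}(G)=\int\big(G_{11}\partial_{2}^{2}\Psi-2G_{12}\partial_{1}\partial_{2}\Psi+G_{22}\partial_{1}^{2}\Psi\big)\,dx.
\]
The functional $\mathcal{K}$ vanishes on constants and on symmetric gradients. Hence $|\mathcal{K}(g)|=|\mathcal{K}(\nabla v^{t}\nabla v)|\leq C\ell^{2\theta}$. On the other hand, by dominated convergence,
\[
\mathcal{K}(g)=\int f(\ell t)\chi_{2}''(t)\,dt=(c+o(1))\frac{\ell^{\beta}}{\log(1/\ell)}\qquad\text{as }\ell\to0.
\]
This contradicts $2\theta>\beta$.
\end{proof}

\begin{remark}
The following count, which concerns only our method, explains the number $3/5$. Suppose that one step multiplies the frequency by $\lambda$ and the metric error by $\lambda^{-2\theta}$. The Hessian then grows by the factor $\lambda^{1-\theta}$. The off-diagonal error $\lambda^{-2}$ in Lemma \ref{corr} must be within reach of the next step, which requires $\lambda^{-2}\leq\tau\lambda^{-2\theta}$. The interaction with the previous Hessian leaves a diagonal error $\tau\lambda^{\theta-1}$, which must be at most $\lambda^{-2\theta}$. The two conditions are compatible exactly when $\theta\leq3/5$. A natural way to try to go further is to adapt the phases and the normal directions of each step to the Hessian produced by the preceding one.
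\end{remark}

\begin{thebibliography}{99}

\bibitem{B} Yu. F. Borisov, \emph{$C^{1,\alpha}$-isometric immersions of Riemannian spaces}, Dokl. Akad. Nauk SSSR 163 (1965).

\bibitem{CHI} W. Cao, J. Hirsch and D. Inauen, \emph{A Nash--Kuiper theorem for isometric immersions beyond Borisov's exponent}, arXiv:2503.13867.

\bibitem{CHIL} W. Cao, J. Hirsch, D. Inauen and M. Lewicka, \emph{Full flexibility of the Monge--Amp\`ere system in codimension $d_{\ast}-d+1$}, arXiv:2603.28909.

\bibitem{CI} W. Cao and D. Inauen, \emph{Rigidity and flexibility of isometric extensions}, Comment. Math. Helv. 99 (2024), 39--80.

\bibitem{CS1} W. Cao and L. Sz\'ekelyhidi Jr., \emph{Global Nash--Kuiper theorem for compact manifolds}, J. Differential Geom. 122 (2022); arXiv:1906.08608.

\bibitem{CS2} W. Cao and L. Sz\'ekelyhidi Jr., \emph{On the isometric version of Whitney's strong embedding theorem}, arXiv:2306.12879.

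\bibitem{CDS} S. Conti, C. De Lellis and L. Sz\'ekelyhidi Jr., \emph{$h$-principle and rigidity for $C^{1,\alpha}$ isometric embeddings}, in Nonlinear Partial Differential Equations, Abel Symp. 7, Springer, 2012, 83--116.

\bibitem{DS} S. Daneri and L. Sz\'ekelyhidi Jr., \emph{Non-uniqueness and h-principle for H\"older-continuous weak solutions of the Euler equations}, Arch. Ration. Mech. Anal. 224 (2017), 471--514.

\bibitem{DI} C. De Lellis and D. Inauen, \emph{$C^{1,\alpha}$ isometric embeddings of polar caps}, Adv. Math. 363 (2020).

\bibitem{DIS} C. De Lellis, D. Inauen and L. Sz\'ekelyhidi Jr., \emph{A Nash--Kuiper theorem for $C^{1,1/5-\delta}$ immersions of surfaces in 3 dimensions}, Rev. Mat. Iberoam. 34 (2018), 1119--1152.

\bibitem{I} D. Inauen, \emph{Flexibility of codimension one $C^{1,\theta}$ isometric immersions}, arXiv:2603.08382.

\bibitem{IL1} D. Inauen and M. Lewicka, \emph{The Monge--Amp\`ere system in dimension two is fully flexible in codimension two}, arXiv:2504.03582.

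\bibitem{IL2} D. Inauen and M. Lewicka, \emph{Flexibility for the Monge--Amp\`ere system implies flexibility for isometric immersions into Riemannian manifolds}, arXiv:2611.24712.

\bibitem{Ka} A. K\"all\'en, \emph{Isometric embedding of a smooth compact manifold with a metric of low regularity}, Ark. Mat. 16 (1978), 29--50.

\bibitem{Ku} N. H. Kuiper, \emph{On $C^{1}$-isometric imbeddings I, II}, Proc. Kon. Acad. Wet. Amsterdam A 58 (1955), 545--556, 683--689.

\bibitem{L} M. Lewicka, \emph{Full flexibility of isometric immersions of metrics with low H\"older regularity in Poznyak theorem's dimension}, arXiv:2511.16305.

\bibitem{LL} M. Lewicka and H. Li, \emph{Flexibility of the isometric immersion system in arbitrary dimension and codimension and the energy scaling of prestrained thin films}, arXiv:2607.15838.

\bibitem{N} J. Nash, \emph{$C^{1}$ isometric imbeddings}, Ann. of Math. 60 (1954), 383--396.

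\bibitem{W} H. Whitney, \emph{The self-intersections of a smooth $n$-manifold in $2n$-space}, Ann. of Math. 45 (1944), 220--246.

\bibitem{Z} Z. Zhao, \emph{A Nash--Kuiper theorem for isometric immersions in a high codimension}, arXiv:2507.15808.

\end{thebibliography}

\end{document}
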